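\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\mc}{\mathcal}
\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\vt}{\mathbin{\overline{\otimes}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Complete isomorphisms of $q$-Araki-Woods algebras]{Completely bounded isomorphisms of $q$-Araki-Woods algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every type III $q$-Araki-Woods factor whose analytic generator $A$ satisfies $\op{Tr}\min(A,A^{-1})=\infty$ is completely isomorphic to the II$_\infty$ amplification of the $|q|$-Gaussian factor in infinitely many variables. Thus the complete isomorphism class of such a factor is independent of its type, of the orthogonal representation and of the sign of $q$. We also prove that every free Araki-Woods factor with separable predual is completely isomorphic to $L(\F_2)$. Both results follow from a transference principle that applies to the algebras themselves rather than to their multipliers.
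\end{abstract}
\maketitle

\section{Introduction}

How much of a von Neumann algebra is remembered by its underlying operator space? For amenable algebras, if one works up to \textbf{complete isomorphism}, the answer is: very little. Christensen and Sinclair \cite{CS} proved that every infinite-dimensional injective factor with separable predual is completely isomorphic to $\op B(\ell_2)$. Beyond amenability there is more than one class. For instance, the \textbf{w$^\ast$-completely bounded approximation property} of Cowling and Haagerup \cite{CH} is preserved by complete isomorphisms of preduals, and it holds for some non-injective factors and fails for others. Constructions of complete isomorphisms between non-injective factors are scarce. The basic one is due to Arias \cite{Ar}, who showed that the free group factors are all completely isomorphic.

This paper deals with Hiai's \textbf{$q$-Araki-Woods algebras} $\Gamma_q(\HH)$ \cite{Hi}. They are built from a parameter $q\in(-1,1)$ and an orthogonal representation $U_t=A^{it}$ of $\R$ on a real Hilbert space $\HH_\R$. The case $q=0$ gives Shlyakhtenko's free Araki-Woods factors \cite{Sh1}, and the trivial representation gives the $q$-Gaussian algebras \cite{BS,BKS}. As von Neumann algebras they are very diverse. For non-trivial $U$ they are factors of type III$_\lambda$, and every $\lambda\in(0,1]$ occurs \cite{KSW}. Isono \cite{Is} recently computed their $\tau$-invariants and, extending work of Houdayer, Shlyakhtenko and Vaes \cite{HSV}, found a continuum of non-isomorphic examples with the same $\tau$-invariant. The parameter matters too. Following the non-isomorphism theorems of Caspers \cite{Ca} and of Ding and Tan \cite{DT}, Ding and Yang \cite{DY} proved that the $q$-Gaussian factors $\Gamma_q(\ell_{2,\R})$ are pairwise non-isomorphic. In particular, the algebra distinguishes $q$ from $-q$.

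Our starting point is the work of Avsec, Brannan and Wasilewski \cite{ABW}. They transferred completely bounded radial multipliers from $\Gamma_q(\ell_{2,\R})$ to $\Gamma_q(\HH)$ and deduced the w$^\ast$-complete metric approximation property, which Houdayer and Ricard \cite{HR} had obtained for $q=0$. They also conjectured that radial multipliers are insensitive to the type structure of the algebra. We show that independence of the type holds for the whole operator space.

All Hilbert spaces $\HH_\R$, $\K_\R$ below are separable. We call $(\HH_\R,U)$, or simply $\HH$, \textbf{large} if
\[
\op{Tr}\min(A,A^{-1})=\infty .
\]
An infinite-dimensional representation fails to be large only when $A$ is diagonalisable and its eigenvalues in $(0,1]$, counted with multiplicity, are summable. So $U$ is large if it has a non-zero weakly mixing part, if it is infinite-dimensional with bounded generator, or if it is an infinite multiple of any non-zero representation.

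\begin{thm}\label{Th:Iso}
\begin{enumerate}[{\normalfont (i)}]
\item Let $q\in(-1,1)$ and let $U$ be large and non-trivial. Then $\Gamma_q(\HH)$ is completely isomorphic to $\op B(\ell_2)\vt\Gamma_{|q|}(\ell_{2,\R})$.
\item For every $U$ with $\dim\HH_\R\geqslant2$, the free Araki-Woods factor $\Gamma_0(\HH)$ is completely isomorphic to $L(\F_2)$.
\end{enumerate}
\end{thm}

For each $q$, then, a single complete isomorphism class contains $q$-Araki-Woods and $(-q)$-Araki-Woods factors of every type III$_\lambda$, $0<\lambda\leqslant1$, including all those whose representation is not almost periodic. Their continuous cores lie in the same class (Corollary \ref{Cor:Core}).

Theorem \ref{Th:Iso} follows, by the decomposition method of Pe\l czy\'nski \cite{Pe} used in \cite{CS,Ar}, from the next transference principle. It has constant one and places no restriction on the algebra being transferred.

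\begin{thm}\label{Th:Retract}
Let $|p|\leqslant|q|<1$, let $\HH$ be arbitrary and let $\K$ be large. Then there are complete contractions
\[
\Gamma_p(\HH)\longrightarrow \op B(\ell_2)\vt\Gamma_q(\K)\longrightarrow\Gamma_p(\HH)
\]
whose composition is the identity.
\end{thm}

Unlike the transference theorem of \cite{ABW}, this result goes in both directions between the tracial and the type III algebras, and it allows the parameter to change.

Let us describe the proof and its sources. As in Junge and Zeng \cite{JZ} and in \cite{ABW}, we model the generators of $\Gamma_p(\HH)$ by central limit sums of elementary tensors. One leg is a field operator of $\Gamma_q(\K)$. The other is a matrix, which corrects the modular spectrum and carries Speicher's random commutation signs \cite{Sp}. Related spin and fermionic models appear in the work of Biane \cite{Bi}, Nou \cite{No2}, and Pisier and Shlyakhtenko \cite{PS}. Convergence in distribution of such models gives only an embedding into an ultraproduct. To land in the algebra itself we need upper bounds for norms, uniformly over all matrix coefficients. Such bounds are not automatic: Shlyakhtenko \cite{Sh2} has shown that matrices with fermionic entries do not converge strongly.

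We obtain them in two steps. After a cut-off that almost commutes with the model, its creation parts satisfy the $p$-commutation relations asymptotically \emph{in operator norm}. We then show that, in any bounded representation of these relations, the polynomials in the field operators obey the same upper bounds as on the Fock space, even with coefficients from a commuting C$^\ast$-algebra. This second step does not use the universality of the Fock representation, which was established for small parameters in \cite{JSW} and was identified in \cite{ABW} as an obstacle in general.

Theorem \ref{Th:Iso} is not a full classification. We do not decide whether $|q|$ is an invariant of complete isomorphism. For $q\neq0$ we prove no isomorphism theorem for representations that are not large, and we do not know whether $\Gamma_q(\ell_{2,\R})$ is completely isomorphic to its II$_\infty$ amplification. Our maps are built from ultrafilter limits and are not claimed to be w$^\ast$-continuous.

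The paper is organised as follows. Section \ref{prelim} collects background on operator spaces, $q$-Araki-Woods algebras and modular theory. Section \ref{reps} proves the norm estimate for representations of the commutation relations, and Section \ref{model} constructs the asymptotic model. The two theorems are proved in Section \ref{proofs}.

\section{Preliminaries}\label{prelim}

\subsection{Some notation}
Inner products are linear in the second variable. The symbol $\odot$ stands for the algebraic tensor product, and $\prod_m X_m$ for the $\ell_\infty$-direct sum. We write $\ell_\infty(X)$ when all $X_m$ equal $X$. Throughout, $\omega$ is a non-principal ultrafilter on $\N$.

\subsection{Operator spaces}
Two operator spaces are \textbf{completely isomorphic}, written $X\simeq Y$, if there is a completely bounded bijection $X\to Y$ with completely bounded inverse.

\begin{defn}
We write $X\preccurlyeq Y$ if there are complete contractions $u\colon X\to Y$ and $v\colon Y\to X$ with $vu=\op{Id}_X$.
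\end{defn}

This relation is transitive, and $X\preccurlyeq Y$ implies $Y\simeq X\oplus\ker v$. We use the decomposition method in the following form.

\begin{lem}\label{Lem:Pel}
Let $N$ be a von Neumann algebra and put $\mc N=\op B(\ell_2)\vt N$.
\begin{enumerate}[{\normalfont (i)}]
\item We have $\ell_\infty(\mc N)\preccurlyeq\mc N\preccurlyeq\prod_n(\op M_n\otimes N)$. Moreover $\prod_m(B_m\otimes N)\preccurlyeq\mc N$ for every sequence of matrix algebras $B_m$.
\item If $X\preccurlyeq\mc N\preccurlyeq X$, then $X\simeq\mc N$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The algebras $\ell_\infty(\mc N)$ and $\prod_m(B_m\otimes N)$ are isomorphic to block diagonal subalgebras of $\mc N$. For the remaining relation, send $x\in\mc N$ to the sequence of its upper left $n\times n$ corners, and send a bounded sequence $(x_n)$ to its w$^\ast$-limit along $\omega$.

(ii) Put $Z=\ell_\infty(\mc N)$, so that $Z\simeq\ell_\infty(Z)\simeq Z\oplus Z$. By (i) we have $X\preccurlyeq Z\preccurlyeq X$. Write $Z\simeq X\oplus X'$ and $X\simeq Z\oplus Z'$. Then
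\[
Z\simeq\ell_\infty(X)\oplus\ell_\infty(X')\simeq X\oplus Z\simeq Z\oplus Z'\oplus Z\simeq X .
\]
The same argument applies with $X=\mc N$.
\end{proof}

\subsection{\texorpdfstring{$q$}{q}-Araki-Woods algebras}
We follow the conventions of \cite{ABW}. Let $\HH_\C$ be the complexification of $\HH_\R$ and $I$ its conjugation. Let $\HH$ be the completion of $\HH_\C$ for the inner product $\langle\xi,\frac{2A}{1+A}\eta\rangle_{\HH_\C}$. Undecorated norms and inner products refer to $\HH$. The space $\HH_q^{\otimes n}$ is $\HH^{\otimes n}$ equipped with the inner product $\langle\xi,\eta\rangle_q=\langle\xi,P^n_q\eta\rangle$, where $P_q^n=\sum_{\sigma\in S_n}q^{\op{inv}(\sigma)}\sigma$ is strictly positive \cite{BS}. The \textbf{$q$-Fock space} is $\mc F_q(\HH)=\bigoplus_{n\geqslant0}\HH_q^{\otimes n}$, with vacuum vector $\Omega$. By \cite{BS,Bo},
\begin{equation}\label{Eq:P}
P_q^{n+1}\leqslant\frac{1}{1-|q|}\,1\otimes P_q^n,\qquad P_q^{k+l}\leqslant C(q)\,P_q^k\otimes P_q^l,
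\end{equation}
where $C(q)=\prod_{n\geqslant1}(1-|q|^n)^{-1}$. The creation operators $a^*(\xi)\zeta=\xi\otimes\zeta$ and their adjoints satisfy
\[
a(\xi)a^*(\eta)-q\,a^*(\eta)a(\xi)=\langle\xi,\eta\rangle1 .
\]
If $(f_k)$ is a finite orthonormal family, the first inequality in \eqref{Eq:P} shows that the row $(a^*(f_k))_k$ has norm at most $(1-|q|)^{-1/2}$. Hence, for arbitrary operator coefficients,
\begin{equation}\label{Eq:Col}
\Big\|\sum_k y_k\otimes a^*(f_k)\Big\|^2\leqslant\frac{\|\sum_k y_k^*y_k\|}{1-|q|},\qquad
\Big\|\sum_{l,k}y_{lk}\otimes a^*(f_l)a(f_k)\Big\|\leqslant\frac{\|[y_{lk}]\|}{1-|q|}.
\end{equation}

The algebra $\Gamma_q(\HH)$ is the von Neumann algebra generated by the operators
\[
W(\xi)=a^*(\xi)+a(I\xi)\qquad(\xi\in\HH_\C).
\]
The vacuum is cyclic and separating for it, and we denote the vacuum state by $\chi$. The modular operator $\Delta$ restricts to $A^{-1}$ on $\HH\subset\mc F_q(\HH)$, so that
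\[
\sigma_t(W(\xi))=W(\Delta^{it}\xi),\qquad \langle I\xi,I\eta\rangle=\langle\Delta^{1/2}\eta,\Delta^{1/2}\xi\rangle\qquad(\xi,\eta\in\HH_\C).
\]
If $U$ is non-trivial, then $\Gamma_q(\HH)$ is a type III factor \cite{KSW}, and so it is $*$-isomorphic to $\op B(\ell_2)\vt\Gamma_q(\HH)$.

Let $\widetilde\Gamma_q(\HH)$ be the unital $*$-algebra generated by the $W(\xi)$. It is the free algebra on the operators $W(\xi)$, with $\xi$ running over a linear basis of $\HH_\C$. It is spanned by the \textbf{Wick words} $W(\zeta)$, $\zeta\in\HH_\C^{\odot n}$, which are determined by $W(\zeta)\Omega=\zeta$. By the Wick formula (see \cite{BKS} and \cite[Section 2]{ABW}), a Wick word of length $n$ is a linear combination of monomials
\begin{equation}\label{Eq:Wick}
a^*(\xi_1)\cdots a^*(\xi_k)\,a(\eta_1)\cdots a(\eta_l)\qquad\text{with } k+l=n .
\end{equation}

We need two results of \cite{ABW}, which build on the tracial estimates of \cite{Av} (see also \cite{Wa}). They are Corollary 4.6 and Theorem 1.1 of that paper; the statement about ranges is recorded in its Section 5.

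\begin{thm}[\cite{ABW}]\label{Th:ABW}
\begin{enumerate}[{\normalfont (i)}]
\item The projection $P_n$ onto the Wick words of length $n$ satisfies $\|P_n\|_{cb}\leqslant C_q(n+1)^2$, where $C_q$ depends only on $q$.
\item There is a net of normal finite rank complete contractions on $\Gamma_q(\HH)$, with ranges in $\widetilde\Gamma_q(\HH)$, that converges to the identity in the point-w$^\ast$ topology.
\end{enumerate}
\end{thm}

The net in (ii) can be taken to be a sequence. Indeed, suitable convex combinations of the preadjoints converge pointwise in norm, and the predual is separable.

\subsection{Modular theory}
The first lemma is standard.

\begin{lem}\label{Lem:Right}
Let $N$ be a von Neumann algebra with a cyclic and separating unit vector $\Omega$ and modular objects $\Delta,J$. Let $\mu>0$ and $0\leqslant\varepsilon\leqslant1$. Suppose that $z\in N$ and that $z\Omega$ lies in the spectral subspace of $\Delta$ for $[e^{-\varepsilon}\mu,e^\varepsilon\mu]$. Then there is $z'\in N'$ with
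\[
\|z'\|\leqslant C_\mu\|z\|,\qquad z'\Omega=z\Omega,\qquad\|z'^*\Omega-\mu^{-1}z^*\Omega\|\leqslant2\varepsilon\mu^{-1}\|z\|,
\]
where $C_\mu$ depends only on $\mu$. If $\varepsilon=0$, then $z'=\mu^{-1/2}Jz^*J$.
\end{lem}
\begin{proof}
Choose a Schwartz function $f$ such that $s\mapsto\int f(t)e^{ist}dt$ has compact support and equals $1$ on $[\log\mu-1,\log\mu+1]$. Since $\Omega$ is separating, $z=\int f(t)\sigma_t(z)dt$. So $z$ is analytic, and $\sigma_{i/2}(z)=\int f(t-\frac i2)\sigma_t(z)dt$ has norm at most $C_\mu\|z\|$. Put $z'=J\sigma_{i/2}(z)^*J$. Then $z'\Omega=z\Omega$ and $z'^*\Omega=\Delta z^*\Omega$. The last estimate follows because $z^*\Omega=J\Delta^{1/2}z\Omega$ lies in the spectral subspace for $[e^{-\varepsilon}\mu^{-1},e^\varepsilon\mu^{-1}]$.
\end{proof}

The second lemma describes the subalgebra generated by finitely many fields. The subspace in it need not be invariant under $U$.

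\begin{lem}\label{Lem:Finite}
Let $\HH_{0,\R}\subset\HH_\R$ be a subspace of finite even dimension $2r$. Put $\HH_0=\HH_{0,\R}+i\HH_{0,\R}\subset\HH$, and let $M_0\subset\Gamma_q(\HH)$ be the von Neumann algebra generated by $W(\HH_0)$. Then restriction to $\mc F_q(\HH_0)$ identifies $M_0$ with a $q$-Araki-Woods algebra $\Gamma_q(\HH_0)$. There are $\xi_1,\dots,\xi_r\in\HH_0$ and $\mu_1,\dots,\mu_r\in(0,1]$ such that the $2r$ vectors
\[
\xi_a,\quad\mu_a^{-1/2}I\xi_a\qquad(1\leqslant a\leqslant r)
\]
form an orthonormal basis of $\HH_0$, and each $\xi_a$ is an eigenvector of the modular operator of $(M_0,\Omega)$ with eigenvalue $\mu_a$.
\end{lem}
\begin{proof}
Restriction to $\mc F_q(\HH_0)=\overline{M_0\Omega}$ is faithful because $\Omega$ is separating. Define a positive operator $\Delta_0$ on $\HH_0$ by $\langle\xi,\Delta_0\eta\rangle=\langle I\eta,I\xi\rangle$. Then $I\Delta_0I=\Delta_0^{-1}$, so $\Delta_0^{-it}$ restricts to an orthogonal group on $\HH_{0,\R}$. For $\xi,\eta\in\HH_0$ we have
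\[
\langle\xi,\eta\rangle_{\HH_\C}=\tfrac12\big(\langle\xi,\eta\rangle+\langle I\eta,I\xi\rangle\big)=\big\langle\xi,\tfrac{1+\Delta_0}{2}\eta\big\rangle .
\]
Thus $\HH_0$ is the Hilbert space associated with this orthogonal group, whose analytic generator is $\Delta_0^{-1}$.

Take an orthonormal basis of eigenvectors for the part of the spectrum of $\Delta_0$ below $1$. The map $I$ carries it to an orthogonal basis for the part above $1$. The fixed space of $\Delta_0$ therefore has even dimension, and it has an orthonormal basis $(f_j)$ contained in $\HH_{0,\R}$. We complete the family with the vectors $(f_{2j-1}+if_{2j})/\sqrt2$.
\end{proof}

\section{Representations of the \texorpdfstring{$q$}{q}-commutation relations}\label{reps}

In this section $\Gamma_q(\HH_0)$ is a $q$-Araki-Woods algebra with $D=\dim\HH_0<\infty$. A \textbf{representation of the $q$-commutation relations} on a Hilbert space $\mc K$ is a linear map $T\colon\HH_0\to\op B(\mc K)$ such that
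\begin{equation}\label{Eq:CCR}
T(\xi)^*T(\eta)-q\,T(\eta)T(\xi)^*=\langle\xi,\eta\rangle1\qquad(\xi,\eta\in\HH_0).
\end{equation}
We extend $T$ linearly to tensors by $T(\xi_1\otimes\dots\otimes\xi_k)=T(\xi_1)\cdots T(\xi_k)$ and $T(\Omega)=1$. We use the same notation for the Fock representation $a^*$. For each $k$, fix an orthonormal basis $(\zeta^k_\alpha)_\alpha$ of $(\HH_0)_q^{\otimes k}$.

The universal $*$-algebra defined by \eqref{Eq:CCR} is spanned by the normally ordered monomials $T(\zeta^k_\alpha)T(\zeta^l_\beta)^*$. In the Fock representation these are linearly independent. To see this, apply a vanishing linear combination to the vectors $\zeta^l_\beta$, where $l$ is the least index that occurs in it. Hence every polynomial identity between creation and annihilation operators on the Fock space holds in every representation. In particular, $T$ gives a unital $*$-homomorphism
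\[
\pi_T\colon\widetilde\Gamma_q(\HH_0)\to\op B(\mc K),\qquad\pi_T(W(\xi))=T(\xi)+T(I\xi)^*\quad(\xi\in\HH_0).
\]
If a unit vector $\Omega'$ is annihilated by all the $T(\xi)^*$, $\xi\in\HH_0$, then
\begin{equation}\label{Eq:Vac}
\langle\Omega',\pi_T(x)\Omega'\rangle=\chi(x),
\end{equation}
since both sides equal the constant term of the normally ordered form of $x$.

\begin{thm}\label{Th:Min}
Let $T$ be a representation of the $q$-commutation relations on $\mc K$, and let $\mc D\subset\op B(\mc K)$ be a C$^\ast$-algebra commuting with $T(\HH_0)$. Then for all finite families $d_i\in\mc D$ and $x_i\in\widetilde\Gamma_q(\HH_0)$,
\[
\Big\|\sum_id_i\,\pi_T(x_i)\Big\|\leqslant\Big\|\sum_id_i\otimes x_i\Big\|_{\mc D\otimes_{\min}\Gamma_q(\HH_0)}.
\]
\end{thm}

We first bound the rows of creation operators, uniformly in their length.

\begin{lem}\label{Lem:Row}
Let $g_k$ be the square of the norm of the row $(T(\zeta^k_\alpha))_\alpha$. Then $g=\sup_kg_k<\infty$.
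\end{lem}
\begin{proof}
Let $\xi=\xi_1\otimes\dots\otimes\xi_k$ and $\eta=\eta_1\otimes\dots\otimes\eta_k$. For $E\subset\{1,\dots,k\}$, write $\xi_E$ for the tensor product of the $\xi_i$, $i\in E$, in increasing order. Put $\op{inv}(E)=|\{(i,i')\in E\times E^c:i>i'\}|$. We claim that
\begin{equation}\label{Eq:Normal}
T(\xi)^*T(\eta)=\sum_{j=0}^kq^{j^2}\sum_{|E|=|F|=k-j}q^{\op{inv}(E)+\op{inv}(F)}\langle\xi_E,\eta_F\rangle_q\,T(\eta_{F^c})T(\xi_{E^c})^* .
\end{equation}
In the product $T(\xi_k)^*\cdots T(\xi_1)^*T(\eta_1)\cdots T(\eta_k)$, use \eqref{Eq:CCR} to move $T(\xi_1)^*$ past the creation operators, then $T(\xi_2)^*$, and so on. The resulting terms are indexed by the sets $E,F$ of contracted indices and a bijection $\sigma\colon E\to F$. Put $j=k-|E|$. An index $i\in E$ contributes $\langle\xi_i,\eta_{\sigma(i)}\rangle$ times $q$ to the power
\[
|\{l\in F^c:l<\sigma(i)\}|+|\{i'\in E:i'>i,\ \sigma(i')<\sigma(i)\}| .
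\]
An index $i\notin E$ contributes $q$ to the power $j+|\{i'\in E:i'>i\}|$. The total exponent is $\op{inv}(F)+\op{inv}(\sigma)+j^2+\op{inv}(E)$. Summing over $\sigma$ gives \eqref{Eq:Normal}.

The map $\xi\mapsto\sum_{|E|=k-j}q^{\op{inv}(E)}\xi_E\otimes\xi_{E^c}$ is the adjoint of the concatenation map
\[
(\HH_0)_q^{\otimes(k-j)}\otimes(\HH_0)_q^{\otimes j}\to(\HH_0)_q^{\otimes k},
\]
which has norm at most $C(q)^{1/2}$ by \eqref{Eq:P}. Write this adjoint as $\xi\mapsto\sum_\mu R^j_\mu\xi\otimes\zeta^j_\mu$, so that $\|R^j_\mu\|\leqslant C(q)^{1/2}$. Then \eqref{Eq:Normal} reads
\[
\big[T(\zeta^k_\alpha)^*T(\zeta^k_\beta)\big]_{\alpha,\beta}=\sum_{j=0}^kq^{j^2}\sum_{\mu,\nu}(R^j_\nu)^*R^j_\mu\otimes T(\zeta^j_\mu)T(\zeta^j_\nu)^* .
\]
The left-hand side has norm $g_k$, and the inner sum has $D^{2j}$ terms. Therefore
\[
g_k\leqslant\sum_{j=0}^kc_jg_j,\qquad c_j=C(q)|q|^{j^2}D^{2j}.
\]
Choose $j_0$ with $\sum_{j>j_0}c_j\leqslant\frac12$. For every $n$ we get
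\[
\max_{k\leqslant n}g_k\leqslant\sum_{j\leqslant j_0}c_jg_j+\frac12\max_{k\leqslant n}g_k .
\]
Each $g_k$ is finite, so $g\leqslant2\sum_{j\leqslant j_0}c_jg_j$.
\end{proof}

With this lemma, the proof of Nou's Khintchine inequality \cite{No1} can be carried out in an arbitrary representation. It gives a bound that is polynomial in the degree. We remove the polynomial by taking powers, a familiar device that is used, for example, in \cite{Br} to prove strong convergence.

\begin{proof}[Proof of Theorem \ref{Th:Min}]
Let $\Pi\colon\mc D\odot\widetilde\Gamma_q(\HH_0)\to\op B(\mc K)$ be the $*$-homomorphism $d\otimes x\mapsto d\,\pi_T(x)$. Suppose first that $y$ is a combination of Wick words of length exactly $n$, with coefficients in $\mc D$. By \eqref{Eq:Wick} we may write
\[
y=\sum_{k+l=n}\sum_{\alpha,\beta}d^{k,l}_{\alpha\beta}\otimes a^*(\zeta^k_\alpha)a^*(\zeta^l_\beta)^* .
\]
The summand with indices $(k,l)$ changes the tensor degree by $k-l$, and these shifts are distinct for distinct summands. So the matrix $[d^{k,l}_{\alpha\beta}]_{\alpha,\beta}$ is the block of $y$ from $(\HH_0)_q^{\otimes l}$ to $(\HH_0)_q^{\otimes k}$. In particular, its norm is at most $\|y\|_{\min}$. Since $\mc D$ commutes with $T(\HH_0)$,
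\[
\Pi(y)=\sum_{k+l=n}\sum_{\alpha,\beta}T(\zeta^k_\alpha)\,d^{k,l}_{\alpha\beta}\,T(\zeta^l_\beta)^* ,
\]
and Lemma \ref{Lem:Row} gives $\|\Pi(y)\|\leqslant g(n+1)\|y\|_{\min}$.

Now let $x\in\mc D\odot\widetilde\Gamma_q(\HH_0)$ have degree at most $n$. We split $x$ into its homogeneous parts and use Theorem \ref{Th:ABW}(i), obtaining $\|\Pi(x)\|\leqslant gC_q(n+1)^4\|x\|_{\min}$. Applied to $(x^*x)^k$, which has degree at most $2kn$, this yields
\[
\|\Pi(x)\|^{2k}\leqslant gC_q(2kn+1)^4\|x\|_{\min}^{2k}.
\]
Take $2k$-th roots and let $k\to\infty$.
\end{proof}

\section{An asymptotic model for \texorpdfstring{$q$}{q}-Araki-Woods algebras}\label{model}

Fix $|p|\leqslant|q|<1$, and write $p=\theta q$ with $\theta\in[-1,1]$. Let $\K$ be large and put $N=\Gamma_q(\K)$. In this section $a^*$, $a$ and $W$ act on $\mc F_q(\K)$. We also fix $\HH_0$, $\xi_1,\dots,\xi_r$ and $\mu_1,\dots,\mu_r$ as in Lemma \ref{Lem:Finite}.

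\begin{thm}\label{Th:Model}
There are matrix algebras $B_m$ with faithful states $\varphi_m$, positive contractions $h_m\in B_m$ and linear maps $T_m\colon\HH_0\to B_m\otimes\op B(\mc F_q(\K))$ with the following properties. Here $\Omega_m\in L^2(B_m,\varphi_m)\otimes\mc F_q(\K)$ is the product of the cyclic vectors, and $\xi,\eta\in\HH_0$.
\begin{enumerate}[{\normalfont (a)}]
\item $\sup_m\|T_m(\xi)\|<\infty$ and $T_m(\xi)^*\Omega_m=0$.
\item $\|[h_m,T_m(\xi)]\|\to0$ and $\|h_m\Omega_m-\Omega_m\|\to0$.
\item $\big\|h_m\big(T_m(\xi)^*T_m(\eta)-p\,T_m(\eta)T_m(\xi)^*-\langle\xi,\eta\rangle1\big)\big\|\to0$.
\item The operator $X_{m,a}=T_m(\xi_a)+T_m(I\xi_a)^*$ belongs to $B_m\otimes N$. The vector $X_{m,a}\Omega_m$ lies in the spectral subspace of the modular operator of $\varphi_m\otimes\chi$ for $[e^{-1/m}\mu_a,e^{1/m}\mu_a]$.
\end{enumerate}
\end{thm}

Largeness enters only through the next lemma.

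\begin{lem}\label{Lem:Clusters}
For every $\varepsilon>0$ there is a sequence of unit vectors $e_k\in\K_\C$ such that, with $\lambda_k=\|Ie_k\|^2$:
\begin{enumerate}[{\normalfont (i)}]
\item the vectors $e_1,Ie_1,e_2,Ie_2,\dots$ are pairwise orthogonal;
\item $e_k$ lies in the spectral subspace of $\Delta$ for $[e^{-\varepsilon}\lambda_k,e^{\varepsilon}\lambda_k]$;
\item $\lambda_k\leqslant1$ and $\sum_k\lambda_k=\infty$.
\end{enumerate}
\end{lem}
\begin{proof}
If the space of invariant vectors is infinite-dimensional, take an orthonormal sequence $(f_j)$ of invariant vectors in $\K_\R$ and put $e_k=(f_{2k-1}+if_{2k})/\sqrt2$.

Otherwise, largeness and the symmetry $I\Delta I=\Delta^{-1}$ show that $\Delta1_{(0,1)}(\Delta)$ has infinite trace on $\K$. For $l\geqslant0$, let $\K_l\subset\K_\C$ be the spectral subspace for $[e^{-(l+1)\varepsilon},e^{-l\varepsilon})$. If every $\K_l$ is finite-dimensional, let $(e_k)$ enumerate orthonormal eigenbases of all of them. If some $\K_l$ is infinite-dimensional, choose unit vectors $e_k\in\K_l$ inductively, with $e_k$ orthogonal to $e_j$ and $\Delta e_j$ for all $j<k$.

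In both cases $\lambda_k=\langle e_k,\Delta e_k\rangle$, which gives (ii) and (iii). For $j\neq k$ we have $\langle Ie_j,Ie_k\rangle=\langle e_k,\Delta e_j\rangle=0$. Finally, each $Ie_j$ lies in the spectral subspace for $(1,\infty)$, so it is orthogonal to every $e_k$.
\end{proof}

To pass from $q$ to $p$ we use Speicher's random signs \cite{Sp}. What we need from them is an estimate in operator norm.

\begin{lem}\label{Lem:Signs}
For every $n$ there are a symmetric $n\times n$ matrix $[\epsilon_{st}]$, with zero diagonal and all other entries $\pm1$, and self-adjoint unitary matrices $\gamma_1,\dots,\gamma_n$ such that
\[
\gamma_s\gamma_t=\epsilon_{st}\gamma_t\gamma_s\quad(s\neq t),\qquad\big\|[\epsilon_{st}-\theta]_{s,t}\big\|\leqslant4n^{3/4}.
\]
\end{lem}
\begin{proof}
Choose the signs $\epsilon_{st}$, $s<t$, independently with mean $\theta$. Let $G$ have zero diagonal and entries $\epsilon_{st}-\theta$ elsewhere. At most $2n^3$ terms of $\op{Tr}G^4$ have non-zero expectation, and each is bounded by $16$. So some choice of signs gives $\|G\|\leqslant(32n^3)^{1/4}\leqslant3n^{3/4}$. The diagonal adds at most $1$ to the norm.

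On $(\C^2)^{\otimes n}$, let $\gamma_s$ act as the Pauli matrix $\sigma_x$ in position $s$, as $\sigma_z$ in the positions $t<s$ with $\epsilon_{st}=-1$, and as the identity elsewhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:Model}]
We write $C$ for constants that do not depend on $m$.

\emph{The construction.} Fix $m$, and let $S=S_1\sqcup\dots\sqcup S_r$ with $|S_a|=m$. Take $e_k$ and $\lambda_k$ from Lemma \ref{Lem:Clusters} with $\varepsilon=1/m$. By part (iii) of that lemma there are disjoint finite sets $J_s\subset\{1,2,\dots\}$, $s\in S$, such that
\[
\Lambda_s=\sum_{k\in J_s}\lambda_k\in[1,2].
\]
For $s\in S_a$, let $B^{(s)}$ be the matrix algebra with matrix units $E^s_{kl}$, $k,l\in\{0\}\cup J_s$. Give it the state with density matrix
\[
w_s\Big(E^s_{00}+\sum_{k\in J_s}\frac{\lambda_k}{\mu_a}E^s_{kk}\Big),\qquad w_s=\frac{\mu_a}{\mu_a+\Lambda_s}.
\]
Put $\kappa_s=1-w_s$. Then $\kappa_s=w_s\Lambda_s/\mu_a\geqslant\frac12$ and $w_s\geqslant\mu_a/3$. The modular group of this state satisfies
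\begin{equation}\label{Eq:Mod}
\sigma_t(E^s_{0k})=(\mu_a/\lambda_k)^{it}E^s_{0k}\qquad(k\in J_s).
\end{equation}
Take $(\gamma_s)_{s\in S}$ from Lemma \ref{Lem:Signs} with $n=rm$, and give the matrix algebra containing them its normalised trace. Let $(B_m,\varphi_m)$ be the tensor product of this algebra and all the $B^{(s)}$.

Label the orthonormal basis of $\HH_0$ by pairs $j=(a,\pm)$, with $\eta_{(a,+)}=\xi_a$ and $\eta_{(a,-)}=\mu_a^{-1/2}I\xi_a$. For $s\in S_a$ and $k\in J_s$ define
\begin{align*}
b_{k,(a,+)}&=\kappa_s^{-1/2}E^s_{0k},& f_{k,(a,+)}&=e_k,\\
b_{k,(a,-)}&=\Big(\frac{\lambda_k}{\mu_a\kappa_s}\Big)^{1/2}E^s_{k0},& f_{k,(a,-)}&=\lambda_k^{-1/2}Ie_k .
\end{align*}
The vectors $f_{k,j}$ are orthonormal. For $j=(a,\pm)$ and $s\in S_a$ put
\[
\alpha_{s,j}=\sum_{k\in J_s}\gamma_sb_{k,j}\otimes a^*(f_{k,j}),\qquad n_{s,j}=\sum_{k\in J_s}b_{k,j}^*b_{k,j},
\]
and set both equal to zero for $s\notin S_a$. For $s\in S_a$ we have
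\[
n_{s,(a,+)}=\kappa_s^{-1}(1-E^s_{00}),\qquad n_{s,(a,-)}=w_s^{-1}E^s_{00}.
\]
These operators commute with each other, have mean $1$, and have norm at most $C$. Finally, define
\[
T_m(\eta_j)=\frac1{\sqrt m}\sum_{s\in S}\alpha_{s,j},\qquad Z_j=\frac1m\sum_{s\in S}n_{s,j},
\]
and extend $T_m$ linearly.

\emph{Properties (a) and (d).} The first inequality in \eqref{Eq:Col} gives $\|T_m(\eta_j)\|^2\leqslant\|Z_j\|/(1-|q|)\leqslant C$. The annihilation operators kill the vacuum, so (a) holds. The definitions give
\[
X_{m,a}=\frac1{\sqrt m}\sum_{s\in S_a}\kappa_s^{-1/2}\sum_{k\in J_s}\gamma_sE^s_{0k}\otimes W(e_k).
\]
So (d) follows from \eqref{Eq:Mod} and Lemma \ref{Lem:Clusters}(ii).

\emph{The commutation relations.} For $s\neq t$, the algebras $B^{(s)}$ and $B^{(t)}$ commute and the corresponding vectors $f_{k,j}$ are orthogonal. Hence
\[
\alpha_{s,i}^*\alpha_{t,j}=q\,\epsilon_{st}\,\alpha_{t,j}\alpha_{s,i}^*\qquad(s\neq t).
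\]
On the diagonal we have $\alpha_{s,i}^*\alpha_{s,j}=\delta_{ij}n_{s,j}+qR_{s,ij}$. Here
\[
R_{s,ij}=\sum_{k,l\in J_s}b_{k,i}^*b_{l,j}\otimes a^*(f_{l,j})a(f_{k,i})
\]
if $s\in S_a$ and $i,j\in\{(a,+),(a,-)\}$, and $R_{s,ij}=0$ otherwise. Since $\epsilon_{ss}=0$ and $p=\theta q$, we obtain
\begin{equation}\label{Eq:Rel}
T_m(\eta_i)^*T_m(\eta_j)-p\,T_m(\eta_j)T_m(\eta_i)^*-\delta_{ij}Z_j
=\frac qm\sum_sR_{s,ij}+\frac qm\sum_{s,t}(\epsilon_{st}-\theta)\,\alpha_{t,j}\alpha_{s,i}^* .
\end{equation}
We show that both terms on the right tend to zero in norm.

The coefficient matrix of $\sum_sR_{s,ij}$ is block diagonal, with blocks $[b_{k,i}^*b_{l,j}]_{l,k\in J_s}$. For $i=j=(a,+)$, the block is $\kappa_s^{-1}[E^s_{kl}]_{l,k}$. This is $\kappa_s^{-1}$ times the flip on $\C^{J_s}\otimes\C^{J_s}$, so its norm is at most $2$. For $i=j=(a,-)$, the block is diagonal with entries $\lambda_k(\mu_a\kappa_s)^{-1}E^s_{00}$, so its norm is at most $2/\mu_a$. For $i\neq j$ the block is zero. By the second inequality in \eqref{Eq:Col}, $\|\sum_sR_{s,ij}\|\leqslant C$.

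Next, let $(v_s)_{s\in S}$ be the standard row vectors. The row $(\alpha_{s,j})_{s\in S}$ equals
\[
\sum_s\sum_{k\in J_s}(v_s\otimes\gamma_sb_{k,j})\otimes a^*(f_{k,j}).
\]
By \eqref{Eq:Col}, the square of its norm is at most $\max_s\|n_{s,j}\|/(1-|q|)\leqslant C$. The last sum in \eqref{Eq:Rel} is the product of such a row, the scalar matrix $[\epsilon_{st}-\theta]$ and the adjoint of such a row. By Lemma \ref{Lem:Signs}, its norm is at most $Cm^{3/4}$. Altogether,
\begin{equation}\label{Eq:Rel2}
\big\|T_m(\eta_i)^*T_m(\eta_j)-p\,T_m(\eta_j)T_m(\eta_i)^*-\delta_{ij}Z_j\big\|\leqslant Cm^{-1/4}.
\end{equation}

\emph{The cut-off.} Each $Z_j$ is an average of $m$ independent, uniformly bounded variables of mean $1$. It is therefore close to $1$ in $L^2$, although not in norm. Put
\[
Q=\sum_j(Z_j-1)^2,\qquad h_m=(1+m^{1/4}Q)^{-1}.
\]
Then $\varphi_m(Q)\leqslant C/m$, and so
\[
\|(1-h_m)\Omega_m\|^2\leqslant\varphi_m(1-h_m)\leqslant m^{1/4}\varphi_m(Q)\to0 .
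\]
The operator $n_{s,i}$ commutes with $\alpha_{t,j}$ for $s\neq t$, so
\[
[Z_i,T_m(\eta_j)]=m^{-3/2}\sum_s[n_{s,i},\alpha_{s,j}]
\]
has norm at most $Cm^{-1/2}$. Consequently
\[
\|[h_m,T_m(\eta_j)]\|\leqslant m^{1/4}\|[Q,T_m(\eta_j)]\|\leqslant Cm^{-1/4},
\]
which completes the proof of (b). The $Z_j$ commute with each other, so
\[
\|h_m(Z_j-1)\|\leqslant\sup_{x\geqslant0}\frac{\sqrt x}{1+m^{1/4}x}\leqslant m^{-1/8}.
\]
Together with \eqref{Eq:Rel2}, this proves (c).
\end{proof}

\section{Proofs of Theorems \ref{Th:Iso} and \ref{Th:Retract}}\label{proofs}

We keep $p$, $q$, $\K$ and $N=\Gamma_q(\K)$ as in Section \ref{model}, and put $\mc N=\op B(\ell_2)\vt N$. We begin with a local form of Theorem \ref{Th:Retract}.

\begin{prop}\label{Prop:Local}
Suppose that $\HH$ is infinite-dimensional, and let $E\subset\widetilde\Gamma_p(\HH)$ be a finite-dimensional subspace. Then there are complete contractions $u\colon E\to\mc N$ and $v\colon\mc N\to\Gamma_p(\HH)$ such that $vu(x)=x$ for all $x\in E$.
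\end{prop}
\begin{proof}
Choose $\HH_{0,\R}\subset\HH_\R$ of finite even dimension with $E\subset\widetilde\Gamma_p(\HH_0)$. Apply Lemma \ref{Lem:Finite} with the parameter $p$. It identifies a subalgebra $M_0\subset\Gamma_p(\HH)$ with $\Gamma_p(\HH_0)$, generated by the elements $c_a=W(\xi_a)$. Take the model of Theorem \ref{Th:Model}. Since $\widetilde\Gamma_p(\HH_0)$ is the free algebra on the $c_a$ and $c_a^*$, there is a unital $*$-homomorphism
\[
\pi_m\colon\widetilde\Gamma_p(\HH_0)\to B_m\otimes N,\qquad\pi_m(c_a)=X_{m,a}.
\]
It satisfies $\pi_m(W(\xi))=T_m(\xi)+T_m(I\xi)^*$ for all $\xi\in\HH_0$. By (a), the sequence $(\pi_m(x))_m$ is bounded for each $x$. Define
\[
u_m\colon E\to B_m\otimes N,\qquad u_m(x)=h_m\pi_m(x)h_m .
\]

\emph{Step 1: $\lim_{m\to\omega}\|u_m\|_{cb}\leqslant1$.} Choose integers $k_m$ and contractions $x^{(m)}\in\op M_{k_m}\otimes E$ with
\[
\|(\op{Id}\otimes u_m)(x^{(m)})\|\geqslant\|u_m\|_{cb}-1/m .
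\]
Write $x^{(m)}=\sum_id_i^{(m)}\otimes x_i$ in a fixed basis $(x_i)$ of $E$. The sequences $(d_i^{(m)})_m$ are bounded, because the coordinate functionals are completely bounded.

Represent the C$^\ast$-ultraproduct of the algebras $\op M_{k_m}\otimes B_m\otimes\op B(\mc F_q(\K))$ faithfully on a Hilbert space. The sequences $(h_m)$ and $(T_m(\xi))$ define operators $h$ and $T(\xi)$. The first tensor legs define a representation of $\prod_m\op M_{k_m}$ commuting with them. By (b), $h$ commutes with every $T(\xi)$. So the closure $\mc K$ of the range of $h$ reduces all these operators. By (c), the restriction of $T$ to $\mc K$ is a representation of the $p$-commutation relations.

Let $\mc D$ be the image of $\prod_m\op M_{k_m}$ in $\op B(\mc K)$, and let $d_i\in\mc D$ be the image of $(d_i^{(m)})_m$. Theorem \ref{Th:Min}, with the parameter $p$, gives
\begin{align*}
\lim_{m\to\omega}\|(\op{Id}\otimes u_m)(x^{(m)})\|&\leqslant\Big\|\sum_id_i\,\pi_{T|_{\mc K}}(x_i)\Big\|\leqslant\Big\|\sum_id_i\otimes x_i\Big\|_{\mc D\otimes_{\min}M_0}\\
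&\leqslant\Big\|\sum_i(d_i^{(m)})_m\otimes x_i\Big\|_{(\prod_m\op M_{k_m})\otimes_{\min}M_0}=\sup_m\|x^{(m)}\|\leqslant1 .
\end{align*}

\emph{Step 2: a left inverse.} Let $\mc H$ be the ultraproduct of the Hilbert spaces $L^2(B_m,\varphi_m)\otimes\mc F_q(\K)$, and put $\Omega_\omega=(\Omega_m)_\omega$. We now write $h$, $T(\xi)$ and $\pi(x)$ for the operators on $\mc H$ defined by $(h_m)$, $(T_m(\xi))$ and $(\pi_m(x))$. As in Step 1, $T$ restricts to a representation of the $p$-commutation relations on the closure of the range of $h$. This subspace contains $\Omega_\omega=h\Omega_\omega$, and $T(\xi)^*\Omega_\omega=0$. By \eqref{Eq:Vac}, there is an isometry
\[
V\colon\mc F_p(\HH_0)\to\mc H,\qquad Vx\Omega=\pi(x)\Omega_\omega\qquad(x\in\widetilde\Gamma_p(\HH_0)).
\]
It satisfies $\pi(x)V=Vx$. It also satisfies $hV=V$, because $h$ commutes with each $\pi(x)$ and fixes $\Omega_\omega$. The map
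\[
\Psi\colon\prod_m(B_m\otimes N)\to\op B(\mc F_p(\HH_0)),\qquad\Psi((y_m)_m)=V^*(y_m)_\omega V
\]
is unital and completely positive. Moreover $\Psi((u_m(x))_m)=x$ for all $x\in E$.

We check that $\Psi$ takes its values in $M_0$. Let $J$ be the modular conjugation of $(M_0,\Omega)$ and put $c_a'=\mu_a^{-1/2}Jc_a^*J$. These operators generate $M_0'$. By Lemma \ref{Lem:Right},
\[
c_a'\Omega=c_a\Omega,\qquad c_a'^*\Omega=\mu_a^{-1}c_a^*\Omega .
\]
By (d), the same lemma applies to $X_{m,a}$ with $\varepsilon=1/m$, and gives a bounded sequence $X'_{m,a}\in(B_m\otimes N)'$. The operator $Y_a=(X'_{m,a})_\omega$ commutes with every $y=(y_m)_\omega$, $y_m\in B_m\otimes N$, and
\[
Y_a\Omega_\omega=\pi(c_a)\Omega_\omega,\qquad Y_a^*\Omega_\omega=\mu_a^{-1}\pi(c_a^*)\Omega_\omega .
\]
Hence, for $x\in\widetilde\Gamma_p(\HH_0)$,
\[
Y_aVx\Omega=\pi(xc_a)\Omega_\omega=Vc_a'x\Omega,\qquad Y_a^*Vx\Omega=\mu_a^{-1}\pi(xc_a^*)\Omega_\omega=Vc_a'^*x\Omega .
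\]
Thus $Y_aV=Vc_a'$ and $V^*Y_a=c_a'V^*$. It follows that
\[
c_a'V^*yV=V^*Y_ayV=V^*yY_aV=V^*yVc_a' .
\]
The range of $\Psi$ is self-adjoint, so it commutes with all of $M_0'$ and is contained in $M_0$.

\emph{Step 3: conclusion.} Put $\rho_m=\max(1,\|u_m\|_{cb})$. By Step 1, $\rho_m\to1$ along $\omega$. So $x\mapsto(\rho_m^{-1}u_m(x))_m$ is a complete contraction from $E$ to $\prod_m(B_m\otimes N)$, and its composition with $\Psi$ is still the inclusion $E\subset M_0\subset\Gamma_p(\HH)$. It remains to use the relation $\prod_m(B_m\otimes N)\preccurlyeq\mc N$ from Lemma \ref{Lem:Pel}(i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:Retract}]
Adding an infinite-dimensional trivial summand to $\HH_\R$ produces an algebra that contains $\Gamma_p(\HH)$ as the range of a conditional expectation. So we may assume that $\HH$ is infinite-dimensional. Let $(\Phi_n)$ be a sequence as in Theorem \ref{Th:ABW}(ii) for $\Gamma_p(\HH)$. Let $u^{(n)}$ and $v^{(n)}$ be the maps given by Proposition \ref{Prop:Local} for the range of $\Phi_n$. Define
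\begin{align*}
u&\colon\Gamma_p(\HH)\to\ell_\infty(\mc N),& u(x)&=\big(u^{(n)}\Phi_n(x)\big)_n,\\
v&\colon\ell_\infty(\mc N)\to\Gamma_p(\HH),& v((y_n)_n)&=\text{w}^\ast\text{-}\lim_{n\to\omega}v^{(n)}(y_n).
\end{align*}
Both maps are complete contractions, and $vu(x)=\text{w}^\ast\text{-}\lim_n\Phi_n(x)=x$. Therefore $\Gamma_p(\HH)\preccurlyeq\ell_\infty(\mc N)\preccurlyeq\mc N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:Iso}]
(i) Put $M=\Gamma_q(\HH)$, $F=\Gamma_{|q|}(\ell_{2,\R})$ and $\mc F=\op B(\ell_2)\vt F$. The trivial representation on $\ell_{2,\R}$ is large, so Theorem \ref{Th:Retract} gives $M\preccurlyeq\mc F$. Since $\HH$ is large and $M$ is of type III, it also gives $F\preccurlyeq\op B(\ell_2)\vt M\cong M$. By Lemma \ref{Lem:Pel}(i),
\[
\mc F\preccurlyeq\prod_n(\op M_n\otimes F)\preccurlyeq\prod_n(\op M_n\otimes M)\preccurlyeq\op B(\ell_2)\vt M\cong M .
\]
Lemma \ref{Lem:Pel}(ii) now shows that $M\simeq\mc F$.

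(ii) Keep this notation with $q=0$, so that $F=L(\F_\infty)$. Voiculescu \cite{Vo} proved that the fundamental group of $F$ contains the positive rationals. If $z_n\in F$ are orthogonal projections of trace $2^{-n}$, $n\geqslant1$, then $z_nFz_n\cong\op M_n\otimes F$. Hence
\[
\mc F\preccurlyeq\prod_n(\op M_n\otimes F)\preccurlyeq F .
\]
We also have $M\preccurlyeq\mc F$ by Theorem \ref{Th:Retract}. By Lemma \ref{Lem:Pel}(ii), it suffices to prove $F\preccurlyeq M$ in order to conclude that $M\simeq\mc F$.

If $U$ is trivial, then $M$ is a free group factor and contains $F$ with expectation. If $U$ is non-trivial and large, the relation was proved in (i). In the remaining case $A$ has an eigenvalue $\lambda\in(0,1)$. Then $M$ contains with expectation the free Araki-Woods factor of the corresponding two-dimensional subrepresentation, and the centraliser of the vacuum state on that factor is isomorphic to $L(\F_\infty)$ \cite[Section 6]{Sh1}. So $M\simeq\mc F$ in every case, including $M=L(\F_2)$.
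\end{proof}

We finish with the application mentioned in the introduction.

\begin{cor}\label{Cor:Core}
Let $M$ be a $q$-Araki-Woods factor covered by part (i) or (ii) of Theorem \ref{Th:Iso}. For every continuous action of a second countable, amenable, locally compact group $G$ on $M$, the crossed product $M\rtimes G$ is completely isomorphic to $M$. In particular, so is the continuous core of $M$.
\end{cor}
\begin{proof}
With $\mc F$ as above, we have shown that $M\preccurlyeq\mc F\preccurlyeq M$. The crossed product is the fixed point algebra of a continuous action of $G$ on $M\vt\op B(L^2(G))$ \cite[Chapter X]{Ta}. Averaging with an invariant mean gives a unital completely positive projection onto it. Together with Lemma \ref{Lem:Pel}(i), this yields
\[
M\rtimes G\preccurlyeq\op B(\ell_2)\vt M\preccurlyeq\prod_n(\op M_n\otimes M)\preccurlyeq\prod_n(\op M_n\otimes\mc F)\cong\ell_\infty(\mc F)\preccurlyeq\mc F .
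\]
Conversely, take unit vectors in $L^2(G)$ whose supports shrink to the identity. The point-w$^\ast$ limit along $\omega$ of the associated slice maps is a completely contractive left inverse of the canonical embedding $M\subset M\rtimes G$. So $\mc F\preccurlyeq M\preccurlyeq M\rtimes G$, and Lemma \ref{Lem:Pel}(ii) gives $M\rtimes G\simeq\mc F\simeq M$.
\end{proof}

\end{document}
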